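\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\spinc}{\mathrm{Spin}^c}

\title[The Pseudo-Isotopy Problem]{On the Pseudo-Isotopy Problem for Definite 4-Manifolds}
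\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth pseudo-isotopies of simply connected 4-manifolds. We prove that the pseudo-isotopy group of $\CP^2$, and of every closed simply connected definite 4-manifold with $b_2>0$, has infinitely many components. Thus Cerf's theorem fails for all these manifolds. The pseudo-isotopies are the identity at both ends. They are built by inserting $\CP^3$ along a 2-sphere, and are detected by constraints from family Seiberg--Witten theory. The same construction shows that Cerf's theorem fails for every simply connected non-spin symplectic 4-manifold with $b^+\equiv3\pmod 4$. We also obtain infinitely many fibrations of $\CP^2\times S^1$ over the circle that are topologically but not smoothly isotopic.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact smooth manifold and let $I=[0,1]$. A \emph{pseudo-isotopy} of $X$ is a diffeomorphism of $X\times I$ that is the identity near $X\times\{0\}\cup\partial X\times I$. Pseudo-isotopies form a topological group $\cC(X)$, and we write $P(X)=\pi_0\,\cC(X)$. The level-preserving ones are the isotopies starting at the identity, and they form a contractible subgroup.

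\begin{Question}[Pseudo-Isotopy Problem]\label{q:main}
Suppose that $X$ is simply connected. Can every pseudo-isotopy of $X$ be deformed to an isotopy? Equivalently, is $P(X)$ trivial?
\end{Question}

Cerf \cite{Cerf} proved that the answer is yes in dimensions at least five, and Hatcher--Wagoner \cite{HW} found the obstructions that a fundamental group introduces. In dimension four, Perron \cite{Perron} and Quinn \cite{Quinn} proved the topological version of Cerf's theorem. Quinn also proved the smooth version after connected sum with copies of $S^2\times S^2$; see \cite{GGHKP} for the completion of his arguments.

Without stabilization, the smooth answer can be negative. By Kreck \cite{Kreck}, a diffeomorphism of a closed simply connected 4-manifold that acts trivially on homology is the top of a pseudo-isotopy. So $P(X)\ne1$ whenever $X$ has an exotic diffeomorphism. The first examples are due to Ruberman \cite{Ruberman}, and many others followed, for instance in \cite{BKgluing,KM,BKirr}. Recently Kang--Park--Taniguchi \cite{KPT} found exotic diffeomorphisms of all homotopy 4-spheres and homotopy $K3$ surfaces; an example on $S^4$ had been announced by Gabai--Gay--Hartman \cite{GGH}.

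This route gives no information about $\CP^2$, since it is not known whether $\CP^2$ has an exotic diffeomorphism. That question is raised in \cite{KPT}. As far as we know, Question~\ref{q:main} has been open for $\CP^2$ and for every connected sum of copies of it. We answer it using pseudo-isotopies that no invariant of diffeomorphisms can see.

\begin{Definition}
A pseudo-isotopy of $X$ is \textbf{closed} if it is also the identity near $X\times\{1\}$.
\end{Definition}

Let $P(X)^{\ab}$ be the abelianization of $P(X)$. Our main result is the following.

\begin{Theorem}\label{thm:main}
Let $X$ be a closed connected oriented smooth $4$-manifold with $b_1(X)=0$ and definite intersection form.
\begin{enumerate}[label=(\arabic*)]
\item\label{main1} Suppose that $X$ is simply connected and $b_2(X)=n\geq1$. Then there are $r=n+\binom n3$ closed pseudo-isotopies that generate a subgroup $\Z^r\subset P(X)$, and this subgroup injects into $P(X)^{\ab}$. In particular, $\cC(\CP^2)$ has infinitely many components.
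\item\label{main2} Let $Z\subset X$ be a compact simply connected submanifold of codimension zero such that $H_2(Z;\Q)\to H_2(X;\Q)$ is nonzero. Then $Z$ has a closed pseudo-isotopy whose extension by the identity has infinite order in $P(X)^{\ab}$. In particular, it has infinite order in $P(Z)^{\ab}$.
\end{enumerate}
\end{Theorem}

Part~\ref{main1} holds for every smooth structure. Part~\ref{main2} applies, for example, to each disk bundle over $S^2$ with nonzero Euler number, and to $\CP^2\# X'$ for any positive definite $X'$ with $b_1(X')=0$, whatever its fundamental group.

The analytic input is Baraglia's theorem \cite{Bar21,Bar23} that certain families Dirac indices of a bundle of definite 4-manifolds have trivial Chern classes. We associate a closed 6-manifold to a closed pseudo-isotopy. If the pseudo-isotopy is a product of commutators in $P(X)$, its Dirac index is that of a smooth $X$-bundle over a surface. We then construct examples whose index is nonzero.

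\begin{Remark}
The closest earlier use of such a constraint is due to Baraglia--Konno \cite{BK22,BK23}. They used a mod $2$ relation for the families Dirac index to show that a topological $K3$-bundle over the torus is not smoothable, and deduced that $\pi_1\Diff(K3)\to\pi_1\mathrm{Homeo}(K3)$ is not onto. The idea of contradicting a families constraint by a bundle that exists only in a weaker sense is theirs. The cut-and-paste operation that we use is standard in the surgery theory of 6-manifolds; compare \cite{Wall}.
\end{Remark}

With the relation of Baraglia--Konno in place of Baraglia's theorem, the same pseudo-isotopies apply to many indefinite manifolds.

\begin{Theorem}\label{thm:odd}
Let $X$ be a closed simply connected oriented smooth $4$-manifold with $b^+(X)\equiv3\pmod4$. Suppose that $X$ has a $\spinc$ structure $\fs$ of formal dimension zero such that $\SW(X,\fs)$ is odd and $c_1(\fs)$ is not divisible by $8$. Then $X$ has a closed pseudo-isotopy that is nontrivial in $P(X)^{\ab}$.
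\end{Theorem}

By Taubes \cite{Taubes}, this covers every simply connected symplectic 4-manifold with $b^+\equiv3\pmod 4$ whose canonical class is not divisible by $8$, and so all the non-spin ones.

On a closed 3-manifold, homotopic fibrations over the circle are isotopic \cite{LB}. Theorem~\ref{thm:main} gives very small counterexamples in dimension five.

\begin{Corollary}\label{cor:fib}
Let $X$ be a closed simply connected definite smooth $4$-manifold with $b_2(X)>0$, for example $\CP^2$. There are smooth fibrations $p_m\colon X\times S^1\to S^1$, $m\in\Z$, each the composite of the projection with a diffeomorphism of $X\times S^1$, such that any two are joined by a path of topological bundle projections, but no two are joined by a path of smooth submersions.
\end{Corollary}

\begin{Remark}
We do not decide whether $\CP^2$ has an exotic diffeomorphism. Our method also leaves Question~\ref{q:main} open for $S^2\times S^2$ and for the other indefinite rational surfaces.
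\end{Remark}

Section~\ref{sec:FSW} collects what we need from index theory and family Seiberg--Witten theory. Section~\ref{sec:obstruction} derives an obstruction for closed pseudo-isotopies. Section~\ref{sec:sphere} constructs a closed pseudo-isotopy from a 2-sphere and computes its obstruction. Theorems~\ref{thm:main} and~\ref{thm:odd} are proved in Section~\ref{sec:proofs}, and Corollary~\ref{cor:fib} in Section~\ref{sec:fib}.

\section{Family Seiberg--Witten theory revisited}\label{sec:FSW}

From now on $X$ is a closed connected oriented smooth 4-manifold with $b_1(X)=0$. Corners are smoothed without comment.

\subsection{The Dirac index}

The Dirac operator of a $\spinc$ structure $\fs$ on $X$ has complex index
\[
k(\fs)=\frac{c_1(\fs)^2-\sigma(X)}{8},
\]
and the Seiberg--Witten moduli space has formal dimension $2k(\fs)-b^+(X)-1$. For a closed $\spinc$ 6-manifold $(Y,\ft)$, the index is the integer
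\begin{equation}\label{eq:index}
\ind(Y,\ft)=\int_Y e^{c_1(\ft)/2}\hat A(Y)=\frac1{48}\big\langle c_1(\ft)^3-c_1(\ft)\,p_1(Y),[Y]\big\rangle .
\end{equation}
It is a $\spinc$ bordism invariant. It is additive under connected sum, and it changes sign when the orientation is reversed and $c_1(\ft)$ is kept fixed.

\begin{Lemma}\label{lem:spinc}
Let an oriented manifold $Y$ be obtained from $Y_0$ by attaching $X\times D^2\times D^j$ along $X\times S^1\times D^j$.
\begin{enumerate}[label=(\arabic*)]
\item Every $\spinc$ structure on $Y_0$ extends over $Y$.
\item Suppose that $j=0$ and $Y$ is closed. If an extension restricts to $\fs$ on $X\times\{0\}$, then the indices of all extensions agree modulo $k(\fs)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The obstruction to an extension lies in $H^3(Y,Y_0;\Z)\cong H^1(X;\Z)=0$. Two extensions differ by an element of $H^2(Y,Y_0;\Z)\cong\Z$. In case (2), the generator maps to the Poincar\'e dual $f$ of $X\times\{0\}$. This submanifold has trivial normal bundle, so $f^2=0$. Twisting by $f$ therefore changes \eqref{eq:index} by
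\[
\int_Y f\,e^{c_1(\ft)/2}\hat A(Y)=\int_Xe^{c_1(\fs)/2}\hat A(X)=k(\fs).\qedhere
\]
\end{proof}

Now let $E\to B$ be a smooth oriented $X$-bundle over a closed oriented surface, and let $\ft$ be a $\spinc$ structure on $E$. After a choice of spin structure on $B$, it determines a $\spinc$ structure on the vertical tangent bundle with the same first Chern class. Let $D\in K(B)$ be the index of the resulting family of Dirac operators. The families index theorem gives
\begin{equation}\label{eq:family}
\ind(E,\ft)=\langle c_1(D),[B]\rangle .
\end{equation}

\subsection{Two constraints on families over surfaces}

The first constraint is due to Baraglia \cite{Bar21,Bar23}. We include the short proof of the case that we need.

\begin{Proposition}\label{prop:definite}
Suppose that $b^+(X)=0$ and that $\ft$ restricts on a fiber to a $\spinc$ structure $\fs$ with $k(\fs)=0$. Then $c_1(D)=0$.
\end{Proposition}

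\begin{proof}
Take a finite-dimensional approximation of the families monopole map \cite{BF}, \cite[Section~2]{BK22}. Since $b_1(X)=b^+(X)=0$, it is a fiberwise pointed $S^1$-equivariant map of sphere bundles
\[
\Psi\colon S^{V_0\oplus U}\longrightarrow S^{V_1\oplus U}
\]
that restricts to the identity on $S^U$. Here $U$ is a real vector bundle with trivial $S^1$-action, which we may take to be a product. The $V_i$ are complex vector bundles with the scalar action, and $[V_0]-[V_1]=D$. They have a common rank $a$, because $k(\fs)=0$. We may assume $a\geq1$.

Let $\tau_0,\tau_1$ be the equivariant Thom classes of the source and target. They have the same degree, so $\Psi^*\tau_1=\beta\tau_0$ for some $\beta\in H^0_{S^1}(B)=\Z$. Restricting to $S^U$ gives an equality of equivariant Euler classes in $H^*_{S^1}(B)=H^*(B)[x]$:
\[
x^a+c_1(V_1)x^{a-1}=\beta\big(x^a+c_1(V_0)x^{a-1}\big).
\]
Hence $\beta=1$ and $c_1(V_0)=c_1(V_1)$.
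\end{proof}

Let $H^+\to B$ be the bundle of self-dual harmonic 2-forms along the fibers. The second constraint is the following.

\begin{Proposition}[{\cite[Corollary~1.3]{BK22}}]\label{prop:BK}
Suppose that $b^+(X)\equiv3\pmod4$ and that $\ft$ restricts on a fiber to a $\spinc$ structure $\fs$ of formal dimension zero with $\SW(X,\fs)$ odd. Then $c_1(D)\equiv w_2(H^+)\pmod2$.
\end{Proposition}

We treat the two situations together.

\begin{Definition}
The pair $(X,\fs)$ is \textbf{admissible of modulus $0$} if $b^+(X)=0$ and $k(\fs)=0$. It is \textbf{admissible of modulus $2$} if $b^+(X)\equiv3\pmod4$, the formal dimension of $\fs$ is zero, and $\SW(X,\fs)$ is odd.
\end{Definition}

In the second case $k(\fs)=(b^+(X)+1)/2$ is even. So for an admissible pair of modulus $q$, the integer $k(\fs)$ vanishes in $\Z/q$, where $\Z/0$ means $\Z$.

\begin{Corollary}\label{cor:vanish}
Let $(X,\fs)$ be admissible of modulus $q$. Let $E\to B$ be a smooth oriented $X$-bundle over a closed oriented surface whose monodromy acts trivially on $H^2(X;\mathbb R)$. If a $\spinc$ structure $\ft$ on $E$ restricts to $\fs$ on a fiber, then $\ind(E,\ft)=0$ in $\Z/q$.
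\end{Corollary}

\begin{proof}
The flat bundle with fiber $H^2(X;\mathbb R)$ is trivial, and the space of its maximal positive subspaces is contractible. Thus $H^+$ is trivial. Now combine \eqref{eq:family} with Propositions~\ref{prop:definite} and~\ref{prop:BK}.
\end{proof}

\section{An obstruction to the triviality of a pseudo-isotopy}\label{sec:obstruction}

Fix an embedded arc in $S^2$, identified with $I$, together with a coorientation. Given a closed pseudo-isotopy $F$ of $X$, cut $X\times S^2$ along $X\times I$ and reglue by $F$. Since $F$ is the identity near both ends, the result is a closed oriented smooth 6-manifold $E_F$. It still contains $X\times\{z\}$ for each $z$ outside the arc, and we call such a submanifold a \emph{fiber}.

There are two other descriptions of $E_F$. If we extend the arc to an equator, then
\begin{equation}\label{eq:clutch}
E_F=(X\times D^2)\cup_{\hat F}(X\times D^2),
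\end{equation}
where $\hat F$ is the extension of $F$ by the identity to $X\times S^1$. If we view the arc as a cross-section of an annulus in $S^2$, then
\begin{equation}\label{eq:torus}
E_F=T_F\cup(X\times\partial I\times D^2),
\end{equation}
where $T_F$ is the mapping torus of $F\colon X\times I\to X\times I$.

\begin{Definition}
Let $(X,\fs)$ be admissible of modulus $q$. For a closed pseudo-isotopy $F$, put
\[
\cI(F,\fs)=\ind(E_F,\ft)\in\Z/q,
\]
where $\ft$ is any $\spinc$ structure on $E_F$ that restricts to $\fs$ on a fiber.
\end{Definition}

By \eqref{eq:clutch} and Lemma~\ref{lem:spinc}, such a $\ft$ exists and the value does not depend on it. Reflection of $S^2$ in the equator containing the arc gives an orientation-reversing diffeomorphism $E_F\to E_{F^{-1}}$ that is the identity on a fiber. Hence
\begin{equation}\label{eq:inverse}
\cI(F^{-1},\fs)=-\cI(F,\fs).
\end{equation}

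The next proposition is our obstruction. The commutators in its statement are commutators of arbitrary pseudo-isotopies, not only of closed ones.

\begin{Proposition}\label{prop:obstruction}
Let $(X,\fs)$ be admissible of modulus $q$, and let $F_1,\dots,F_m$ be closed pseudo-isotopies of $X$. If $[F_1]+\dots+[F_m]=0$ in $P(X)^{\ab}$, then
\[
\cI(F_1,\fs)+\dots+\cI(F_m,\fs)=0\quad\text{in }\Z/q .
\]
\end{Proposition}

\begin{proof}
We have $H_1(B\cC(X);\Z)=P(X)^{\ab}$. So there is a compact connected oriented surface $\Sigma$ with $m$ boundary circles, and a smooth bundle $V\to\Sigma$ with fiber $X\times I$ and structure group $\cC(X)$, whose restriction to the $i$-th boundary circle is $T_{F_i}$. The boundary of $V$ has three parts:
\begin{itemize}
\item the bottom, which is $X\times\Sigma$;
\item the side, which is $T_{F_1}\sqcup\dots\sqcup T_{F_m}$;
\item the top, which is a smooth $X$-bundle $E^\circ\to\Sigma$.
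\end{itemize}
The monodromies of $E^\circ$ are pseudo-isotopic to the identity, so they act trivially on cohomology. Since each $F_i$ is closed, $E^\circ$ is a product over $\partial\Sigma$.

The side meets the bottom and the top in $2m$ copies of $X\times S^1$. Along a neighborhood $X\times S^1\times D^1\subset\partial V$ of each copy, attach $X\times D^2\times D^1$. Call the resulting oriented 7-manifold $\hat V$. Let $B$ be the closed surface obtained by capping $\Sigma$ with disks, and let $E\to B$ be the $X$-bundle obtained by capping $E^\circ$ with copies of $X\times D^2$. By \eqref{eq:torus}, with a suitable orientation,
\[
\partial\hat V=E\ \sqcup\ -(X\times B)\ \sqcup\ \epsilon\,(E_{F_1}\sqcup\dots\sqcup E_{F_m}).
\]
The sign $\epsilon=\pm1$ is the same for all $i$, because every circle in $\partial\Sigma$ carries the boundary orientation.

Give $X\times\Sigma$ the product of $\fs$ with a spin structure on $\Sigma$. This extends over $V$, which deformation retracts to its bottom. By Lemma~\ref{lem:spinc}(1) it extends further over $\hat V$. On each fiber $X\times I$ of $V$ it is the pullback of $\fs$. Therefore it restricts to $\fs$ on a fiber of every component of $\partial\hat V$.

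By Corollary~\ref{cor:vanish}, the indices of $E$ and $X\times B$ vanish in $\Z/q$. Bordism invariance of the index now gives the result.
\end{proof}

Applying the proposition to $F,G,(FG)^{-1}$ and using \eqref{eq:inverse}, we see that
\begin{equation}\label{eq:additive}
\cI(FG,\fs)=\cI(F,\fs)+\cI(G,\fs).
\end{equation}
Thus $\cI(\,\cdot\,,\fs)$ is a well-defined homomorphism on the subgroup of $P(X)^{\ab}$ represented by closed pseudo-isotopies.

\section{Pseudo-isotopies along 2-spheres}\label{sec:sphere}

\subsection{Local model}

Let $Z$ be a compact simply connected oriented smooth 4-manifold, possibly with boundary. Fix a class $a\in H_2(Z;\Z)$ with $\langle w_2(Z),a\rangle=0$. We regard
\[
Q=Z\times I\times[0,1]
\]
as a cobordism from $Q_0=Z\times I\times\{0\}$ to $Q_1=Z\times I\times\{1\}$. Form the interior connected sum
\[
M=Q\,\#\,\CP^3 .
\]
Let $\ell\in H_2(\CP^3)$ be the class of a line, and let $h\in H^2(\CP^3)$ be the dual generator.

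The 6-manifold $M$ is simply connected. By the Hurewicz theorem and general position, the class $a-\ell\in H_2(M)$ is represented by an embedded 2-sphere $S$ in its interior. Since $\CP^3$ is spin, $w_2(M)$ vanishes on $S$, so the normal bundle of $S$ is trivial. Perform surgery on $S$:
\[
M_0=M\setminus\mathrm{int}(S\times D^4),\qquad W_a=M_0\cup(D^3\times S^3).
\]
A neighborhood of the boundary has not been changed. So $W_a$ is again a cobordism from $Q_0$ to $Q_1$, and it is a product along $\partial(Z\times I)\times[0,1]$.

\begin{Lemma}\label{lem:hcob}
$W_a$ is a simply connected $h$-cobordism.
\end{Lemma}

\begin{proof}
The sphere $S$ has codimension four, so $M_0$ is simply connected, and then so is $W_a$. Fix $i\in\{0,1\}$. It suffices to prove that $H_*(W_a,Q_i)=0$.

We have $H_*(Q,Q_i)=0$. Hence $H_j(M,Q_i)$ is $\Z$ for $j=2,4$ and is zero otherwise, with generators $\ell$ and a hyperplane $\CP^2\subset\CP^3$.

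By excision, $H_j(M,M_0)$ is $\Z$ for $j=4,6$ and is zero otherwise. The map $H_4(M,Q_i)\to H_4(M,M_0)$ is intersection with $S$. It is an isomorphism, since $\CP^2\cdot S=-1$. The sequence of the triple $(M,M_0,Q_i)$ now shows that $H_j(M_0,Q_i)$ is $\Z$ for $j=2,5$ and is zero otherwise. The generators are $\ell$ and $[S\times S^3]$.

Finally, $H_j(W_a,M_0)$ is $\Z$ for $j=3,6$ and is zero otherwise. The connecting map of the triple $(W_a,M_0,Q_i)$ sends the generator in degree three to $\pm[S]$, which is $\mp\ell$ in $H_2(M_0,Q_i)$. It sends the generator in degree six to $\pm[S\times S^3]$. Both maps are isomorphisms, so $H_*(W_a,Q_i)=0$.
\end{proof}

Since $W_a$ has dimension six, the $h$-cobordism theorem \cite{Smale}, in its form relative to the boundary, gives a diffeomorphism
\[
\Phi\colon Z\times I\times[0,1]\longrightarrow W_a
\]
that is the identity near $Q_0\cup\partial(Z\times I)\times[0,1]$. Its restriction to $Q_1$ is a diffeomorphism $F$ of $Z\times I$ that is the identity near the whole boundary. In other words, $F$ is a closed pseudo-isotopy of $Z$.

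\subsection{The index of the local model}

Suppose now that $Z\subset X$ has codimension zero; we allow $Z=X$. Extend $F$ by the identity to $X\times I$. Thicken the arc $I\subset S^2$ to a square $I\times[0,1]$, so that $Q\subset X\times S^2$. By the choice of $\Phi$, replacing $Q$ by $W_a$ is the same as cutting along $X\times I$ and regluing by $F$ or $F^{-1}$, according to the coorientation of the arc.

\begin{Definition}
Let $F_a$ be the one of $F^{\pm1}$ for which
\[
E_{F_a}\cong\big((X\times S^2)\setminus\mathrm{int}\,Q\big)\cup W_a
\]
by this identification. We call $F_a$ a \textbf{pseudo-isotopy along $a$}.
\end{Definition}

The choices made in constructing $F_a$ do not affect the following formula.

\begin{Proposition}\label{prop:formula}
Let $(X,\fs)$ be admissible of modulus $q$, and put $t=\frac12\langle c_1(\fs),a\rangle$. Then $t$ is an integer, and
\[
\cI(F_a,\fs)=\frac{t^3-t}{6}\quad\text{in }\Z/q .
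\]
\end{Proposition}

\begin{proof}
The class $c_1(\fs)$ reduces to $w_2(X)$, which vanishes on $a$. So $t\in\Z$.

The manifold $E_{F_a}$ is obtained from $(X\times S^2)\#\CP^3$ by surgery on $S$. Give $X\times S^2$ the product of $\fs$ with the spin structure of $S^2$, and give $\CP^3$ the $\spinc$ structure with first Chern class $2th$. The first Chern class of their connected sum takes the value $2t-2t=0$ on $S$. A $\spinc$ structure on $S\times D^4$ is determined by its first Chern class, so the connected sum structure extends over the trace of the surgery.

The induced structure on $E_{F_a}$ restricts to $\fs$ on a fiber outside the square. By bordism invariance, its index is the sum of the indices of $X\times S^2$ and $\CP^3$. The first is zero by \eqref{eq:index}, since $c_1$ and $p_1$ are pulled back from $X$. As $p_1(\CP^3)=4h^2$, the second is
\[
\frac{(2t)^3-4\cdot 2t}{48}=\frac{t^3-t}{6}.\qedhere
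\]
\end{proof}

\section{Nontrivial pseudo-isotopies}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

The group $\cC(X)$ does not depend on the orientation, so we may assume that $X$ is negative definite. By Donaldson's theorem \cite{Don87}, $H_2(X;\Z)/\mathrm{torsion}$ has a basis $e_1,\dots,e_n$ with $e_i\cdot e_j=-\delta_{ij}$. Every vector $c=(c_1,\dots,c_n)\in\{\pm1\}^n$ is characteristic. Hence there is a $\spinc$ structure $\fs_c$ with $\langle c_1(\fs_c),e_i\rangle=c_i$. It satisfies $c_1(\fs_c)^2=-n=\sigma(X)$, so $(X,\fs_c)$ is admissible of modulus $0$.

For \ref{main1}, take $Z=X$ and put
\[
F_i=F_{4e_i}\quad(1\le i\le n),\qquad F_{ijk}=F_{2(e_i+e_j+e_k)}\quad(1\le i<j<k\le n).
\]
These classes are divisible by two, so $w_2(X)$ vanishes on them. For $F_i$ we have $t=2c_i$. For $F_{ijk}$ we have $t=c_i+c_j+c_k$, and $t^3=7t+6c_ic_jc_k$ because each coordinate squares to $1$. Proposition~\ref{prop:formula} gives
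\begin{equation}\label{eq:values}
\cI(F_i,\fs_c)=c_i,\qquad \cI(F_{ijk},\fs_c)=c_i+c_j+c_k+c_ic_jc_k .
\end{equation}

Distinct square-free monomials are linearly independent as functions on $\{\pm1\}^n$. So the $r=n+\binom n3$ functions of $c$ in \eqref{eq:values} are linearly independent. By Proposition~\ref{prop:obstruction} and \eqref{eq:inverse}, an integral linear relation among the classes of the $F_i$ and $F_{ijk}$ in $P(X)^{\ab}$ would give the same relation among these functions. Hence there is no such nontrivial relation.

It remains to see that these classes commute in $P(X)$. By shrinking the $I$-coordinate, a closed pseudo-isotopy can be deformed so that its support lies in $X\times(0,\frac12)$, and also so that it lies in $X\times(\frac12,1)$. Thus any two closed pseudo-isotopies commute in $P(X)$. This proves \ref{main1}.

For \ref{main2}, choose $a_0\in H_2(Z;\Z)$ with nonzero image in $H_2(X;\Q)$. The vectors $c\in\{\pm1\}^n$ span $\Q^n$, so $\langle c_1(\fs_c),a_0\rangle\neq0$ for some $c$. For $a=4a_0$ we then have $|t|\geq2$, and therefore $\cI(F_a,\fs_c)\neq0$ in $\Z$. By Proposition~\ref{prop:obstruction}, $F_a$ has infinite order in $P(X)^{\ab}$. Extension by the identity is a homomorphism $P(Z)\to P(X)$, so $F_a$ also has infinite order in $P(Z)^{\ab}$. \qed

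\subsection{Proof of Theorem~\ref{thm:odd}}

The pair $(X,\fs)$ is admissible of modulus $2$. Write $c_1(\fs)=2^ju\,c_0$, where $c_0$ is primitive and $u$ is odd. By hypothesis, $j\le2$. Choose $y\in H_2(X;\Z)$ with $\langle c_0,y\rangle=1$, and put $a=2^{2-j}y$.

Then $\langle c_1(\fs),a\rangle=4u$. This is even, so $w_2(X)$ vanishes on $a$, and $F_a$ is defined with $Z=X$. We have $t=2u$, so
\[
\cI(F_a,\fs)=\frac{u(4u^2-1)}{3}\equiv1\pmod 2 .
\]
By Proposition~\ref{prop:obstruction}, $F_a$ is nontrivial in $P(X)^{\ab}$. \qed

\begin{Remark}
If $8$ divides $c_1(\fs)$, then $4$ divides $t$ and $(t^3-t)/6$ is always even. This agrees with Konno's theorem \cite{Konno} that, for such $\spinc$ structures, the determinant of the families Dirac index over a surface has a square root.
\end{Remark}

\section{Non-isotopic fibrations over the circle}\label{sec:fib}

Let $X$ be as in Corollary~\ref{cor:fib}, oriented so that it is negative definite. By \eqref{eq:values}, there are a closed pseudo-isotopy $F$ and an admissible $\fs$ of modulus $0$ with $\cI(F,\fs)=1$. Let $p\colon X\times S^1\to S^1$ be the projection, and put
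\[
p_m=p\circ\hat F^{\,m},\qquad m\in\Z .
\]

\begin{Lemma}\label{lem:top}
$\hat F$ is topologically isotopic to a homeomorphism $\hat G$ with $p\circ\hat G=p$.
\end{Lemma}

\begin{proof}
The group of topological pseudo-isotopies of a closed simply connected 4-manifold is connected \cite{Perron,Quinn,GGHKP}. Choose a path $A_s$, $s\in[0,1]$, in this group with $A_0=F$ and $A_1=\id$. Let $f_s$ be the restriction of $A_s$ to $X\times\{1\}$, so that $f_0=f_1=\id$. Define
\[
G_s(x,v)=(f_{sv}(x),v).
\]
Each $G_s^{-1}A_s$ is the identity on both ends of $X\times I$. These homeomorphisms form a path from $F$ to the level-preserving homeomorphism $G=G_1^{-1}$. Extend the path by the identity to $X\times S^1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fib}]
By Lemma~\ref{lem:top}, each $p_m$ is joined to $p\circ\hat G^{\,m}=p$ by a path of topological bundle projections.

Suppose that $p_m$ and $p_l$ are joined by a path of smooth submersions, which we may take to be smooth in the parameter. By Ehresmann's theorem with a parameter, there is a diffeomorphism $\varphi$ of $X\times S^1$, smoothly isotopic to the identity, such that $p_m=p_l\circ\varphi$. Put
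\[
\psi=\hat F^{\,l}\circ\varphi\circ\hat F^{-m}.
\]
Then $p\circ\psi=p$, and $\psi$ is smoothly isotopic to $\hat F^{\,l-m}$.

By \eqref{eq:clutch}, $E_{F^{l-m}}$ is diffeomorphic to $(X\times D^2)\cup_\psi(X\times D^2)$ by a diffeomorphism that is the identity on one copy of $X\times D^2$. The latter manifold is a smooth $X$-bundle over $S^2$. So Corollary~\ref{cor:vanish} gives $\cI(F^{l-m},\fs)=0$. On the other hand, \eqref{eq:additive} gives $\cI(F^{l-m},\fs)=l-m$. Hence $l=m$.
\end{proof}

\end{document}
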